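\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\B}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\tot}{\mathrm{tot}}

\begin{document}

\title{Recurrent Hamiltonian diffeomorphisms have no finite bars}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed semipositive symplectic manifold, we bound the boundary depth of a Hamiltonian diffeomorphism by a dimensional constant times the spectral norm of any of its iterates. Hence a strongly non-degenerate map whose iterates accumulate at the identity is a pseudo-rotation. We also show that a non-trivial recurrent map forces the manifold to be geometrically uniruled.
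\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Floer theory attaches two numbers to a Hamiltonian diffeomorphism $\phi$ of $M$. The spectral norm $\gamma(\phi)$ is a non-degenerate lower bound for the Hofer norm. The boundary depth $\beta(\phi)$ is the length of the longest finite bar in the barcode. We take both over $\mathbb{Q}$. The map $\phi$ is \textit{recurrent}, or a $\gamma$-approximate identity \cite{GG2}, if
$$
\liminf_{k\to\infty}\gamma(\phi^{k})=0.
$$
Elements of Hamiltonian torus actions are recurrent, and so are pseudo-rotations of $\mathbb{C}P^{n}$ \cite{GG1}. Recurrence is expected to be rare beyond such examples. Following a question of Polterovich \cite{Pol} on aspherical manifolds, \c{C}ineli--Ginzburg--G\"urel \cite{CGG1} made two conjectures.
\begin{enumerate}
\item[(i)] There is no recurrent $\phi\neq id$ unless some $A\in\pi_{2}(M)$ has $\omega(A)>0$ and $c_{1}(A)>0$.
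\item[(ii)] On $\mathbb{C}P^{n}$, a map is recurrent if and only if all its iterates are Morse--Bott, with fixed sets of total Betti number $n+1$.
\end{enumerate}
They also suggested that the periodic points of a recurrent map are all fixed, provided it is \textit{strongly non-degenerate}, that is, all its iterates are non-degenerate.

Several cases are known. Maps of finite order were studied by Atallah--Shelukhin \cite{AS}. In \cite{CGG1} recurrence is excluded for generic maps and for maps with more than $\dim H^{*}(M)$ hyperbolic periodic points, and the strongly non-degenerate case is settled on surfaces. Alizadeh--Shelukhin \cite{AlS} treat all maps of surfaces of positive genus, autonomous flows on symplectically hyperbolic manifolds, and functions of the moment map on monotone toric manifolds. For prime iterates and for $p$-adic actions see \cite{Sh3}.

We say $M$ is \textit{semipositive} if no $A\in\pi_{2}(M)$ has $\omega(A)>0$ and $3-n\leq c_{1}(A)<0$. This covers all monotone manifolds and all manifolds of dimension at most six. We say $M$ is \textit{geometrically uniruled} if, for every compatible almost complex structure $J$, every point lies on a non-constant $J$-holomorphic sphere. We prove the following.

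\begin{theorem}\label{main}
Let $\phi$ be a Hamiltonian diffeomorphism of a closed connected semipositive symplectic manifold $M$ of dimension $2n$.
\begin{enumerate}
\item For all integers $1\leq l\leq k$,
$$
\beta(\phi^{l})\leq(12n+26)\,\gamma(\phi^{k}).
$$
\item If $\phi$ is recurrent, then no iterate of $\phi$ has a finite bar, and every non-degenerate iterate has exactly $\dim H^{*}(M;\mathbb{Q})$ fixed points.
\item If $\phi$ is recurrent and $\phi\neq id$, then $M$ is geometrically uniruled. In particular, conjecture \textup{(i)} holds for $M$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $l=k$, Kislev--Shelukhin \cite{KS} proved $(1)$ with constant one. The content of $(1)$ is that a later iterate controls all earlier ones, with a constant independent of $k$ and $\phi$.
\end{remark}

The strategy resembles that of Sun's work \cite{Sun} on relative symplectic cohomology, which builds on McLean \cite{McL}. There an index bounded condition lets the degree of a generator control its action. Most of a large complex over the Novikov ring can then be ignored, and the rest is filtered with a fixed first page, finite in each degree. This finiteness bounds the torsion. Our argument has similar steps, for an equivariant Floer complex.

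Here is a sketch for $l=1$. Suppose $\gamma(\phi^{k})<\epsilon$, and take a large prime $p\equiv1\pmod k$. The Floer complexes of $\phi,\phi^{1+k},\phi^{1+2k},\dots,\phi^{p}$ are linked by maps that are invertible up to $T^{\epsilon}$. These maps do not respect the $\mathbb{Z}/p$-symmetry of the last complex, but they come in families parametrized by configuration spaces of a cylinder. By homological stability, a class of degree $i$ in these spaces needs at most $2i$ points, and each point costs action $\epsilon$. This is analogous to the index bounded condition. We get a filtration of the Borel complex of $\phi^{p}$ with one copy of the complex of $\phi$ in each degree, while all other layers are killed by $T^{2\epsilon}$. So in the first $O(p)$ degrees, the torsion exceeding $O(p\epsilon)$ has total length $O(p)$. On the other hand, the equivariant pair-of-pants product turns a bar of length $\ell$ into $p$ bars of length $p\ell$. Letting $p\to\infty$ gives $\ell=O(\epsilon)$.

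As an application we obtain the strongly non-degenerate case of conjecture (ii) in every dimension.

\begin{proposition}\label{cpn}
A strongly non-degenerate Hamiltonian diffeomorphism of $\mathbb{C}P^{n}$ is recurrent if and only if it has exactly $n+1$ periodic points. On any closed connected semipositive manifold, the periodic points of a strongly non-degenerate recurrent map are all fixed.
\end{proposition}
\begin{proof}
By Theorem \ref{main} $(2)$, the sets $\mathrm{Fix}(\phi)\subset\mathrm{Fix}(\phi^{l})$ both have $\dim H^{*}(M;\mathbb{Q})$ elements, so they are equal. That pseudo-rotations of $\mathbb{C}P^{n}$ are recurrent is proved in \cite{GG1}.
\end{proof}

Section \ref{sec:back} collects the Floer theory that we use. We build the filtration in Section \ref{sec:fil} and deduce Theorem \ref{main} in Section \ref{sec:tor}. Section \ref{sec:ex} gives examples.

\begin{remark}
We do not prove conjecture (i) for negative monotone manifolds that are not semipositive. Nor do we prove the Morse--Bott assertion of conjecture (ii). For degenerate iterates we only show that there are no finite bars over $\mathbb{Q}$.
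\end{remark}

\section{Backgrounds}\label{sec:back}

For a field $\kk$, let $\Lambda$ be the Novikov field of series $\sum a_{i}T^{\lambda_{i}}$ with $a_{i}\in\kk$ and real $\lambda_{i}\to+\infty$. Let $v$ be its valuation, $\Lambda_{0}$ the valuation ring and $\Lambda_{+}$ the maximal ideal. Finitely presented $\Lambda_{0}$-modules are closed under kernels, cokernels and extensions. Such a module $X$ is the sum of a free module and a torsion module $X_{\tor}=\bigoplus\Lambda_{0}/T^{a_{i}}$. The \textit{length} of $X_{\tor}$ is $\sum a_{i}$, and it is additive in short exact sequences of torsion modules. For $\lambda\geq0$ we put
$$
|X|_{\lambda}:=\mathrm{length}(T^{\lambda}X_{\tor})=\sum_{i}\max(a_{i}-\lambda,0).
$$
This number does not increase when we pass to a submodule, or to a quotient of a torsion module.

\begin{lemma}\label{length}
Let $X'\to X\to X''$ be an exact sequence of finitely presented modules, whose first map is injective after tensoring with $\Lambda$. Then $|X|_{\lambda'+\lambda''}\leq|X'|_{\lambda'}+|X''|_{\lambda''}$.
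\end{lemma}
\begin{proof}
By the injectivity, $X'_{\tor}\to X_{\tor}\to X''_{\tor}$ is exact. So the kernel $K$ of $T^{\lambda''}X_{\tor}\to T^{\lambda''}X''_{\tor}$ lies in the image of $X'_{\tor}$, and $T^{\lambda'}K$ has length at most $|X'|_{\lambda'}$. The module $T^{\lambda'+\lambda''}X_{\tor}/T^{\lambda'}K$ is a quotient of $T^{\lambda''}X_{\tor}/K$, which has length at most $|X''|_{\lambda''}$.
\end{proof}

\subsection{Barcodes and spectral invariants}
From now on $M$ is semipositive and $S^{1}=\mathbb{R}/\mathbb{Z}$. For a non-degenerate $H:S^{1}\times M\to\mathbb{R}$, the Floer complex $CF(H)$ is the free $\Lambda_{0}$-module on all one-periodic orbits, contractible or not \cite{HS,MS}. It is $\mathbb{Z}/2$-graded, and each solution is weighted by $T$ to the power of its topological energy. Up to isomorphism it depends only on the time-one map $\phi$, and so do the pair-of-pants products.

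The differential vanishes modulo $\Lambda_{+}$. Hence $CF(H)$ is a direct sum of copies of $\Lambda_{0}$ and of complexes
\begin{equation}\label{bar}
\Lambda_{0}x\to\Lambda_{0}y,\qquad dx=T^{\ell}y,\quad\ell>0.
\end{equation}
The numbers $\ell$ are the lengths of the finite bars. Their maximum is $\beta(\phi)$, which is zero if there are none, and their sum is $\beta_{\tot}(\phi)$. The PSS map identifies $HF(H)\otimes\Lambda$ with the quantum cohomology $H^{*}(M;\Lambda)$. For a non-zero class $a$ we set
$$
c(a,H):=\min\{\lambda\mid T^{\lambda}a\text{ lies in the image of }HF(H)\}.
$$
For $w\in\mathbb{Z}$, the function $H^{(w)}(t,\cdot):=wH(wt,\cdot)$ generates $\phi^{w}$. The spectral norm $\gamma(\phi)$ is the infimum of $c(1,H)+c(1,H^{(-1)})$ over all $H$ generating $\phi$. Both $\gamma$ and $\beta$ are Lipschitz in the Hofer metric, which defines them for degenerate maps \cite{MS,Ush}.

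\begin{lemma}\label{field}
Fix a non-degenerate $H$. For all but finitely many primes $p$, the bar lengths and the number $c(1,H)$ are the same over $\mathbb{F}_{p}$ and over $\mathbb{Q}$.
\end{lemma}
\begin{proof}
The matrix $D$ of the differential and a cocycle $z$ representing $1$ have integer coefficients. Let $\mu_{i}$ denote the least valuation of an $i\times i$ minor, and let $r$ be the rank of $D$. By the Smith normal form, the bar lengths are the numbers $\mu_{i}(D)-\mu_{i-1}(D)$ for $1\leq i\leq r$, and $c(1,H)=\mu_{r}(D)-\mu_{r+1}(D|z)$. These are unchanged modulo any prime that divides no leading coefficient of a non-zero minor.
\end{proof}

Now assume that $\phi$ is strongly non-degenerate, and write $V_{w}:=CF(H^{(w)})$ for $w\neq0$. In weight zero we use the Morse model, whose cohomology $H^{*}(M;\Lambda_{0})$ is torsion-free. The next lemma is the argument of \cite{KS}.

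\begin{lemma}\label{tau}
Suppose $\gamma(\phi^{k})<\epsilon$ and $\kk=\mathbb{F}_{p}$ with $p$ large. There are even classes $\tau\in H^{*}(V_{k})$ and $\tau'\in H^{*}(V_{-k})$ with product $T^{\epsilon}\cdot1$. If $\bar\tau-\tau$ is a torsion class, then multiplication by $\bar\tau$ from $H^{*}(V_{w})$ to $H^{*}(V_{w+k})$ has kernel and cokernel killed by $T^{\epsilon}$.
\end{lemma}
\begin{proof}
Choose $H'$ generating $\phi^{k}$ with $c(1,H')+c(1,H'^{(-1)})<\epsilon$. By Lemma \ref{field} this also holds over $\mathbb{F}_{p}$. Lift suitable multiples of the unit to $HF(H')$ and $HF(H'^{(-1)})$, and transport them to $V_{\pm k}$. This gives $\tau$ and $\tau'$. Since $H^{*}(M;\Lambda_{0})$ is torsion-free, $\bar\tau\tau'=\tau'\bar\tau=T^{\epsilon}\cdot1$ as well. Now use associativity.
\end{proof}

\subsection{Operations from families of surfaces}\label{sec:op}
Let $\Sigma$ be a punctured sphere with cylindrical ends, each with an integer weight $w$. Let $f:\Sigma\to S^{1}$ equal $wt$ on each end of weight $w$. Then $\kappa=H(f,\cdot)\,df$ is a flat Hamiltonian connection, equal to $H^{(w)}dt$ on the ends. A compact family of such surfaces, which may break along necks at its boundary, defines an operation between the complexes $V_{w}$. It counts rigid solutions of a perturbation of
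$$
(d\xi-X_{\kappa})^{0,1}=0,\qquad\xi:\Sigma\to M.
$$
The one-dimensional moduli spaces give the usual relation between this operation and those of the boundary faces; see \cite{Sei,SZ,AGV} for such parametrized operations. Since our families have high dimension, two points need comment.

The first is bubbling. As in \cite{HS,SW}, we fix one generic $J$ and perturb only the connection. Then all $J$-spheres have $c_{1}\geq0$, those with $c_{1}=0$ sweep out a set of codimension four, and those with $c_{1}\leq1$ miss the periodic orbits. A moduli space of total dimension at most one therefore has no bubbling for generic perturbations, whatever the dimension of the family.

The second is that a perturbed connection is no longer flat, so weights might be negative.

\begin{lemma}\label{flat}
Over $\kk=\mathbb{F}_{p}$, these operations can be defined over $\Lambda_{0}$ so that all boundary relations hold. Modulo $\Lambda_{+}$ they only count solutions close to the horizontal ones, for which $d\xi=X_{\kappa}$.
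\end{lemma}
\begin{proof}
For each $\nu\in\mathbb{N}$, choose regular perturbations for all families by induction on the dimension, compatibly with faces and with breaking. We require that on each fixed family they tend to zero in $C^{\infty}$ as $\nu\to\infty$. On the ends we perturb $H^{(w)}$ by functions vanishing to second order along its orbits. So the weight of a homotopy class does not depend on $\nu$.

Fix a family and $E>0$. By Gromov--Floer compactness, for large $\nu$ every solution of weight at most $E$ is close to a broken nodal solution of the unperturbed equation with the same weight. Such weights form a finite subset of $[0,E]$, and weight zero means horizontal. Hence for large $\nu$ the matrix of the operation has entries in $\Lambda_{0}$. Since $\kk$ is finite, it takes only finitely many values modulo $T^{E}$. So the matrices converge along a fixed non-principal ultrafilter on $\mathbb{N}$. Each relation involves finitely many families, and passes to the limit.

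We include the differentials and the PSS maps, whose weights are bounded below, in this limit. For large $\nu$ the complexes are isomorphic through continuation maps that are the identity modulo $\Lambda_{+}$. So the limit has the usual barcode and spectral invariants.
\end{proof}

\subsection{Equivariant Floer cohomology}
Let $p$ be an odd prime, $\kk=\mathbb{F}_{p}$, $G=\mathbb{Z}/p=\langle g\rangle$ and $R=\Lambda_{0}[[u]]$. The Borel complex of a complex $X$ with a $G$-action is $\B X=X[[u]]\oplus X[[u]]\theta$, with differential
$$
x\mapsto dx+(-1)^{|x|}(g-1)x\,\theta,\qquad x\theta\mapsto dx\,\theta+(-1)^{|x|}(1+g+\dots+g^{p-1})x\,u.
$$
We write $\B_{m}X:=\B X/u^{m}$. The long exact sequence gives an inclusion
\begin{equation}\label{incl}
H^{*}(\B X)/u^{m}\hookrightarrow H^{*}(\B_{m}X).
\end{equation}

Rotation of loops by $1/p$ gives a $G$-action on $V_{lp}$ up to coherent homotopy. We replace $V_{lp}$ by a quasi-isomorphic free complex on which the action is strict; Section \ref{sec:cat} provides one. The group $G$ also permutes the factors of $V_{l}^{\otimes p}$. We use three known facts.
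\begin{enumerate}
\item[(E1)] The equivariant PSS map gives isomorphisms
$$
H^{*}(\B_{m}V_{lp})\otimes\Lambda\cong H^{*}(M;\Lambda)[u,\theta]/(u^{m},\theta^{2}),
$$
compatible with $u$, with truncation and with the ordinary PSS map.
\item[(E2)] The $p$-legged pair-of-pants and its reverse give $R$-linear chain maps
$$
\B(V_{l}^{\otimes p})\xrightarrow{\ \mathcal{P}\ }\B V_{lp}\xrightarrow{\ \mathcal{C}\ }\B(V_{l}^{\otimes p}).
$$
After reducing modulo $\Lambda_{+}$ and inverting $u$, the map $\mathcal{C}\mathcal{P}$ acts on cohomology as $(-1)^{n}u^{n(p-1)}$.
\item[(E3)] If a cocycle $z\in V_{l}$ represents $T^{c}a$ with $a\in H^{*}(M;\kk)$, then (E1) sends $\mathcal{P}(z^{\otimes p})$ to $T^{pc}QSt(a)$, where $QSt$ is the quantum Steenrod operation.
\end{enumerate}
The product was introduced by Seidel \cite{Sei}. The formula in (E2) is the local computation of Shelukhin--Zhao \cite{SZ} at a non-degenerate fixed point, and it applies here by the last sentence of Lemma \ref{flat}. Facts (E1) and (E3) are gluing statements \cite{Wil,AS,BSWX}, for which Section \ref{sec:op} supplies the compactness. For the class $pt$ of a point, the contribution of constant spheres to $QSt(pt)$ is $(-1)^{n}u^{n(p-1)}pt$ \cite{SW}.

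\section{A filtration on the Borel complex}\label{sec:fil}

In this section $\phi$ is strongly non-degenerate, $1\leq l\leq k$ are coprime, and $\gamma(\phi^{k})<\epsilon$. We fix a large prime $p\equiv1\pmod k$, work over $\kk=\mathbb{F}_{p}$, and choose a cocycle representing the class $\tau$ of Lemma \ref{tau}. Put
$$
j:=l(p-1)/k<p,\qquad w_{a}:=l+ak\quad(0\leq a\leq j).
$$
Then $w_{0}=l$ and $w_{j}=lp$. For $a<j$, the number $w_{a}=lp-(j-a)k$ is prime to $p$.

\subsection{A category of cylinders}\label{sec:cat}
We define a topological category $\Z$ with objects $0,\dots,j$. There are no morphisms from $a$ to $a'$ if $a'<a$. For $b=a'-a\geq0$, a point of $\Z(a,a')$ consists of
\begin{enumerate}
\item a length $L\geq0$ and a twist $\vartheta\in S^{1}$;
\item an unordered set of $b$ disjoint closed round discs in $(0,L)\times S^{1}$;
\item a smooth map $f$ to $S^{1}$, defined on $\mathbb{R}\times S^{1}$ minus the centers of the discs. It equals $w_{a}(t+\vartheta)$ for $s\leq0$ and $w_{a'}t$ for $s\geq L$. On each disc it is a constant plus $k$ times the angular coordinate.
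\end{enumerate}
To compose two morphisms, rotate the first by the twist of the second and stack the cylinders. Lengths and twists add. The morphisms of length zero form groups $\Gamma_{a}=\mathbb{Z}/w_{a}$, and $G\subset\Gamma_{j}$. Let $\Conf_{b}$ be the space of $b$ distinct unordered points on the cylinder.

\begin{lemma}\label{top}
The group $\Gamma_{a}$ acts freely on $\Z(a,a')$ by precomposition. Taking the centers of the discs gives a weak equivalence $\Z(a,a')/\Gamma_{a}\to\Conf_{b}$. The space $\Z(a,a+1)$ is connected.
\end{lemma}
\begin{proof}
The action changes only $\vartheta$, so it is free. We may assume $L>0$. Fix $L$, the discs and $\vartheta$. Two choices of $f$ differ by a map $[0,L]\times S^{1}\to S^{1}$ that vanishes on the boundary and is constant on each disc. The space of such maps has contractible components, indexed by the winding number along $[0,L]$. Moving $\vartheta$ once around $S^{1}$ shifts this number by $w_{a}$. So the space of pairs $(\vartheta,f)$ has $w_{a}$ contractible components, and $\Gamma_{a}$ permutes them simply transitively. This proves the second claim.

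For $b=1$, consider the maps $f(s,t+\alpha)-w_{a+1}\alpha$ for $\alpha\in[0,1]$. They have twists $\vartheta-k\alpha/w_{a}$. So they join a morphism to its image under an element of $\Gamma_{a}$, which is a generator because $k$ is prime to $w_{a}$.
\end{proof}

A morphism is a surface as in Section \ref{sec:op}. It has an input of weight $w_{a}$, parametrized by $t+\vartheta$, and an output of weight $w_{a'}$. Each disc is a further input of weight $k$, with $k$ possible parametrizations in which $f=kt$. We insert $\tau$ at each disc and average over the $k^{b}$ parametrizations. This is possible since $p\nmid k$. No ordering of the discs is needed, since $\tau$ is even.

Given composable smooth singular simplices $\sigma_{1},\dots,\sigma_{r}$ in $\Z$, insert necks of all lengths between consecutive cylinders. This gives a family over $\sigma_{1}\times\dots\times\sigma_{r}\times[0,\infty]^{r-1}$. Its faces come from faces of the simplices, from composition in $\Z$ at neck length zero, and from breaking at neck length $\infty$. At length zero we triangulate products of simplices by shuffles. Averaging commutes with all three kinds of faces. So the associated operations make $a\mapsto V_{w_{a}}$ an $A_{\infty}$-module over the dg category of singular chains $C_{*}(\Z;\kk)$. We replace it by a quasi-isomorphic dg module $V$, free over $\Lambda_{0}$. On $V(j)$ the group $G$ now acts strictly, and this is the action by rotation of loops.

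For $a<j$ let $e_{a}\in\kk[\Gamma_{a}]$ be the averaging idempotent, and let $e_{j}=1$. Define a dg category $\I$ over $\kk$ and a left $\I$-module $F$ by
$$
\I(a,a'):=e_{a'}\,C_{*}(\Z(a,a');\kk)\,e_{a},\qquad F(a):=e_{a}V(a).
$$
Choose a point $\zeta_{a}\in\Z(a-1,a)$ for each $a\geq1$, and put $\eta_{a}:=e_{a}\zeta_{a}e_{a-1}$.

\begin{lemma}\label{cone}
The cohomology of the cone of $\eta_{a}:F(a-1)\to F(a)$ is killed by $T^{2\epsilon}$.
\end{lemma}
\begin{proof}
Up to rotations of its source and target, $\zeta_{a}$ acts on cohomology as the product with the average $\bar\tau$ of the $k$ rotations of $\tau$. Rotations commute with the PSS map, so $\bar\tau-\tau$ is torsion. By Lemma \ref{tau}, the kernel and cokernel of $\zeta_{a}$ are killed by $T^{\epsilon}$. Since $\Z(a-1,a)$ is connected, $\zeta_{a}$ and $\eta_{a}$ induce the same map $H^{*}(V(a-1))\to H^{*}(V(a))$. So the kernel and cokernel of $\eta_{a}$ on $H^{*}(F)$ are submodules of those of $\zeta_{a}$.
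\end{proof}

\subsection{Degree bounds the number of discs}
We use homological stability for configuration spaces in the following form.

\begin{theorem}[\cite{Seg,RW}]\label{stab}
For the map $\Conf_{b-1}\to\Conf_{b}$ that adds a point near one end of the cylinder, $H_{i}(\Conf_{b},\Conf_{b-1};\kk)=0$ whenever $2i<b$.
\end{theorem}

We work in the derived category of right $\I$-modules, graded homologically. Let $P_{a}:=\I(-,a)$, and define the \textit{cells}
$$
N_{0}:=P_{0},\qquad N_{a}:=\mathrm{Cone}(\eta_{a}:P_{a-1}\to P_{a})\quad(a\geq1).
$$
For a module $Q$ we write $Q_{a,i}:=H_{i}(Q(a))$, and we call $3i+a$ the \textit{level} of $(a,i)$.

\begin{lemma}\label{level}
If $(N_{a}[i])_{a',i'}\neq0$, then either $(a',i')=(a,i)$, or $(a',i')$ has strictly higher level than $(a,i)$. Moreover $(N_{0})_{0,0}=\kk$.
\end{lemma}
\begin{proof}
We may take $i=0$. The module $N_{a}$ vanishes at objects $a'>a$. By Lemma \ref{top}, its homology at $a$ lies in degree zero, and equals $\kk$ if $a<j$.

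Let $a'<j$. The order of $\Gamma_{a'}$ is prime to $p$, and postcomposition with $\Gamma_{a}$ rotates configurations, which is trivial on homology. So Lemma \ref{top} gives $H_{*}(\I(a',a))=H_{*}(\Conf_{a-a'})$, and $\eta_{a}$ acts by adding a point. For $b=a-a'\geq1$ we get $(N_{a})_{a',i'}=H_{i'}(\Conf_{b},\Conf_{b-1})$. If this is non-zero, then $2i'\geq b$ by Theorem \ref{stab}. Hence $3i'+a'>a$.
\end{proof}

\subsection{Construction of the filtration}
The augmentation of singular chains makes $\kk$ a constant left $\I$-module. Write $\bar Q:=Q\otimes^{L}_{\I}\kk$. Then $\bar N_{0}=\kk$ and $\bar N_{a}=0$ for $a\geq1$. We now attach cells in order of level, in the spirit of \cite{GKR}.

\begin{proposition}\label{filtration}
Let $Q$ be a finite iterated extension of modules $P_{j}[i]$ with $0\leq i\leq d$. Then $Q$ is a retract of a module $S$ that has a filtration with $3d+j+1$ layers, such that
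\begin{enumerate}
\item each layer is a finite direct sum of shifts of cells;
\item the total number of shifts of $N_{0}$ in all layers is at most $\dim H_{*}(\bar Q)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We construct $Q=Q^{0}\to Q^{1}\to\cdots$, where $Q^{r}$ has no homology in negative degrees or in levels less than $r$. All groups $Q^{r}_{a,i}$ will be finite-dimensional. Suppose $Q^{r}$ is given. For each $(a,i)$ of level $r$, choose a basis of $Q^{r}_{a,i}$. A basis element is a map $P_{a}[i]\to Q^{r}$. If $a\geq1$, its composition with $\eta_{a}$ lies in $Q^{r}_{a-1,i}=0$, so it extends to $N_{a}[i]$. Let $S^{r}\to Q^{r}$ be the sum of all these maps from cells, and let $Q^{r+1}$ be its cone. By Lemma \ref{level}, $S^{r}$ has no homology in levels less than $r$, and it surjects onto the homology of $Q^{r}$ in level $r$. The long exact sequence shows that $Q^{r+1}$ has no homology in levels at most $r$.

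Take $r=3d+j+1$. Then $Q^{r}_{j,i}=0$ for $i\leq d$, so every map $Q\to Q^{r}$ is zero. Hence $Q$ is a retract of the fiber $S$ of $Q\to Q^{r}$. This fiber is filtered with layers $S^{0},\dots,S^{r-1}$, which proves $(1)$.

For $(2)$, note that copies of $N_{0}[i]$ occur only in $S^{3i}$. Let $n_{i}$ be their number, and let $U$ be the fiber of $Q^{3i}\to Q^{3i+3}$. It has layers $S^{3i},S^{3i+1},S^{3i+2}$, so $\bar U=\kk^{n_{i}}[i]$. We claim that $H_{i}(\bar U)\to H_{i}(\bar Q^{3i})$ is injective. Granting this,
$$
\dim H_{*}(\bar Q^{3i+3})=\dim H_{*}(\bar Q^{3i})-n_{i}
$$
for every $i$, and $(2)$ follows.

Let us prove the claim. By Lemma \ref{level}, the map $\kk^{n_{i}}=S^{3i}_{0,i}\to U_{0,i}$ is onto. Its composition with $U_{0,i}\to Q^{3i}_{0,i}$ is bijective, because we chose a basis. So $U_{0,i}\to Q^{3i}_{0,i}$ is injective, and the connecting map
\begin{equation}\label{conn}
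Q^{3i+3}_{0,i+1}\to U_{0,i}
\end{equation}
is zero. Next, the connectivity of $Q^{r}$ tends to infinity with $r$, and so does that of $\bar Q^{r}$. For $r\geq3i+4$, passing from $\bar Q^{r}$ to $\bar Q^{r+1}$ only cones off copies of $\kk[i']$ with $i'\geq i+2$, which does not change $H_{i+1}$. Therefore $H_{i+1}(\bar Q^{3i+4})=0$. This means that the natural map
$$
Q^{3i+3}_{0,i+1}\to H_{i+1}(\bar Q^{3i+3})
$$
is onto. Since (\ref{conn}) is zero, naturality shows that the connecting map $H_{i+1}(\bar Q^{3i+3})\to H_{i}(\bar U)$ is zero. This is the claim.
\end{proof}

\section{The induced torsion bounds}\label{sec:tor}

\subsection{Ignoring the short layers}
We keep the assumptions of Section \ref{sec:fil}, and put $\lambda_{m}:=2\epsilon(6m+j)$.

\begin{proposition}\label{upper}
For every $m\geq1$,
$$
|H^{*}(\B_{m}V_{lp})|_{\lambda_{m}}\leq2m\,\beta_{\tot}(\phi^{l}).
$$
\end{proposition}
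\begin{proof}
The group $G$ acts on $P_{j}$ by postcomposition. Let $Q$ be $\B_{m}P_{j}$, shifted so that its $2m$ copies of $P_{j}$ lie in degrees $0,\dots,2m-1$. The differential of $\bar Q$ is zero, so $\dim H_{*}(\bar Q)=2m$. Take $S$ from Proposition \ref{filtration}. It has at most $6m+j$ layers.

Apply the exact functor $\Phi:=-\otimes^{L}_{\I}F$. Up to shift, $\Phi(Q)=\B_{m}V_{lp}$. For $a\geq1$, the cohomology of $\Phi(N_{a})$ is killed by $T^{2\epsilon}$, by Lemma \ref{cone}. The cohomology of $\Phi(N_{0})$ is a direct summand of $H^{*}(V_{l})$. So its rank is at most $h:=\dim H^{*}(M;\kk)$, and its torsion has length at most $\beta_{\tot}(\phi^{l})$.

The ranks of the cohomologies of the layers of $\Phi(S)$ therefore add up to at most $2mh$. By (E1), the retract $\Phi(Q)$ already has cohomology of rank $2mh$. So all connecting maps of the filtration vanish after tensoring with $\Lambda$. We can then apply Lemma \ref{length} at each step, which gives
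$$
|H^{*}\Phi(S)|_{\lambda_{m}}\leq\sum_{r}|H^{*}\Phi(S^{r})|_{2\epsilon}\leq2m\,\beta_{\tot}(\phi^{l}).
$$
The same bound holds for the retract.
\end{proof}

By Lemma \ref{field}, the number $\beta_{\tot}(\phi^{l})$ does not depend on $p$ once $p$ is large. The complex $V_{lp}$ may have exponentially many generators, but they do not enter the bound.

\subsection{Finite bars}
Shelukhin \cite{Sh1} used the map $\mathcal{P}$ to show that total bar length grows under iteration. We need a version that keeps track of the powers of $u$.

\begin{lemma}\label{power}
Let $X$ be the $p$-th tensor power of the complex (\ref{bar}). Then $H^{*}(\B X)[u^{-1}]$ is free over $(R/T^{p\ell})[u^{-1}]$ on $y^{\otimes p}$ and $y^{\otimes p}\theta$. The image of $u^{p}H^{*}(\B X)$ lies in the $R$-span of these two classes.
\end{lemma}
\begin{proof}
Let $X_{i}\subset X$ be spanned by the tensors with at most $i$ factors $x$. For $0<i<p$, the quotient $X_{i}/X_{i-1}$ is a free $G$-module, so its Borel cohomology is killed by $u$. Hence $H^{*}(\B X_{0})\to H^{*}(\B X_{p-1})$ is an isomorphism after inverting $u$, and its image contains $u^{p-1}H^{*}(\B X_{p-1})$.

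Consider the connecting map from $H^{*}(\B(X/X_{p-1}))$ to $H^{*}(\B X_{p-1})$, with $u$ inverted. Rescaling $x$ shows that it is $T^{p\ell}$ times the corresponding map for $\ell=0$. The latter is an isomorphism, because $X$ is acyclic for $\ell=0$. This proves the first claim, and shows that the connecting map is injective. The module $H^{*}(\B(X/X_{p-1}))$ has no $u$-torsion, so the connecting map is injective before inverting $u$ as well. Thus $H^{*}(\B X_{p-1})\to H^{*}(\B X)$ is onto, and the second claim follows.
\end{proof}

\begin{proposition}\label{lower}
Suppose $V_{l}$ has a finite bar of length $\ell$, and let $m=(n+2)p$. Then
$$
|H^{*}(\B_{m}V_{lp})|_{\lambda}\geq p(p\ell-\lambda)\quad\text{for all }\lambda\geq0.
$$
\end{proposition}
\begin{proof}
Let (\ref{bar}) be the corresponding summand of $V_{l}$. Then $X$ is an equivariant direct summand of $V_{l}^{\otimes p}$. Put $Y:=\mathcal{P}(y^{\otimes p})\in H^{*}(\B V_{lp})$. It is a torsion class, since $X\otimes\Lambda$ is equivariantly contractible.

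Apply $\mathcal{C}$, project to $X$, multiply by $u^{p}$ and take the coefficient of $y^{\otimes p}$. By Lemma \ref{power}, this defines an $R$-linear map
$$
\Psi:H^{*}(\B V_{lp})\to R/T^{p\ell}.
$$
By (E2), the coefficients of $\Psi(Y)$ reduce modulo $\Lambda_{+}$ to those of $(-1)^{n}u^{n(p-1)+p}$. So the elements $u^{i}\Psi(Y)$ with $0\leq i<p$ are linearly independent in $\kk[u]/u^{m}$. Hence they span a free $\Lambda_{0}/T^{p\ell}$-module of rank $p$ in $R/(T^{p\ell},u^{m})$. This module is a quotient of the span of $Y,uY,\dots,u^{p-1}Y$ in $H^{*}(\B V_{lp})/u^{m}$. By (\ref{incl}), that span is a torsion submodule of $H^{*}(\B_{m}V_{lp})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} $(1)$ and $(2)$]
Strongly non-degenerate maps are $C^{\infty}$-dense, and both sides of $(1)$ are continuous. So we may assume that $\phi$ is strongly non-degenerate. Replacing $\phi$ by $\phi^{\gcd(l,k)}$, we may assume that $l$ and $k$ are coprime. We may also assume $\ell:=\beta(\phi^{l})>0$. Fix $\epsilon>\gamma(\phi^{k})$.

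By Dirichlet's theorem there are arbitrarily large primes $p\equiv1\pmod k$. For these, $V_{l}$ has a bar of length $\ell$ over $\mathbb{F}_{p}$, by Lemma \ref{field}. With $m=(n+2)p$ we have $\lambda_{m}\leq(12n+26)\epsilon p$. Propositions \ref{upper} and \ref{lower} give
$$
p^{2}\big(\ell-(12n+26)\epsilon\big)\leq2(n+2)p\,\beta_{\tot}(\phi^{l}).
$$
Letting $p\to\infty$, and then $\epsilon\to\gamma(\phi^{k})$, proves $(1)$.

If $\phi$ is recurrent, $(1)$ gives $\beta(\phi^{l})=0$ for every $l\geq1$. If $\phi^{l}$ is also non-degenerate, then its Floer complex has no summand (\ref{bar}). So the number of generators equals $\dim H^{*}(M;\mathbb{Q})$, which proves $(2)$.
\end{proof}

\subsection{The class of a point}
Assume now that $M$ is not geometrically uniruled. So for some $J$, some point lies on no non-constant $J$-sphere. By Gromov compactness, all genus zero invariants with a point constraint then vanish in non-zero classes. Over any $\mathbb{F}_{p}$ with $p$ odd, this gives
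\begin{equation}\label{classical}
QSt(pt)=(-1)^{n}u^{n(p-1)}pt,\qquad pt*a=\alpha(a)\,pt.
\end{equation}
Here $\alpha(a)\in\Lambda$ is the component of $a$ in $H^{0}(M;\Lambda)$. By associativity, $\alpha$ is a ring homomorphism. These identities are used in a similar way in \cite{McD,Sh2,CGG2,BSWX}. We set
$$
\gamma_{pt}(H):=-c(pt,H)-c(pt,H^{(-1)}).
$$

\begin{lemma}\label{hbar}
Suppose $H$ generates $\phi\neq id$. There is $\hbar>0$ such that $\gamma_{pt}(H')\geq\hbar$ for every non-degenerate $H'$ that is $C^{\infty}$-close to $H$, over every $\mathbb{F}_{p}$ with $p$ odd.
\end{lemma}
\begin{proof}
Pick a point $x$ that is not fixed by $\phi$. By compactness there is $\hbar>0$ such that, for all data close to $(H,J)$ and $x$, every Floer cylinder $\xi$ with $\xi(0,0)=x$ has energy at least $\hbar$. The action of $pt$ on $CF(H')$ counts such cylinders, so it is divisible by $T^{\hbar}$.

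The complexes $CF(H')$ and $CF(H'^{(-1)})$ are dual. Hence the images of their cohomologies in $H^{*}(M;\Lambda)$ are dual lattices for the Poincar\'e pairing, and this pairing sends $(a,pt)$ to $\alpha(a)$. So the first lattice contains a class $a$ with $v(\alpha(a))=-c(pt,H'^{(-1)})$. It then also contains $T^{-\hbar}pt*a=T^{-\hbar}\alpha(a)\,pt$. Therefore $c(pt,H')\leq-c(pt,H'^{(-1)})-\hbar$.
\end{proof}

\begin{proposition}\label{point}
Let $H$ generate a strongly non-degenerate $\phi$ with $\gamma(\phi^{k})<\epsilon$. For large primes $p\equiv1\pmod k$ we have, over $\mathbb{F}_{p}$,
$$
c(pt,H^{(p)})\leq p\,c(pt,H)+(12n+4)\epsilon p+O(\sqrt p),
$$
where the implied constant does not depend on $p$.
\end{proposition}
\begin{proof}
We use Proposition \ref{upper} with $l=1$. Abbreviate $c=c(pt,H)$, $m=n(p-1)$, $q=\lceil\sqrt p\,\rceil$ and $\beta_{\tot}=\beta_{\tot}(\phi)$. Let $z\in V_{1}$ be a cocycle representing $T^{c}pt$, and put $Y:=\mathcal{P}(z^{\otimes p})$. By (E3) and (\ref{classical}), the image of $Y$ under (E1) is $\pm T^{pc}u^{m}pt$. So $Y$ is a torsion class in $H^{*}(\B_{m}V_{p})$.

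Let $X$ be the $R$-submodule of $H^{*}(\B_{m}V_{p})$ generated by $T^{\lambda_{m}}Y$. Its length is at most $2m\beta_{\tot}$. Write $u^{i}X/u^{i+1}X\cong\Lambda_{0}/T^{a_{i}}$. Multiplication by $u$ maps each of these quotients onto the next, so $a_{0}\geq a_{1}\geq\cdots$. Their sum is the length of $X$. Hence
$$
a_{q}\leq2m\beta_{\tot}/q=O(\sqrt p).
$$
By the definition of $a_{q}$, some $\chi\in T^{a_{q}}u^{q}+u^{q+1}R$ annihilates $X$. By (\ref{incl}),
$$
\chi T^{\lambda_{m}}Y=u^{m}Y'\quad\text{for some }Y'\in H^{*}(\B V_{p}).
$$
The image of $Y'$ under (E1) is $\pm T^{pc+\lambda_{m}}\chi\,pt$. So $Y'$ is a torsion class in $H^{*}(\B_{q}V_{p})$. By Proposition \ref{upper} it is killed there by $T^{\mu}$, where $\mu=\lambda_{q}+2q\beta_{\tot}$. Thus $T^{\mu}Y'=u^{q}Y''$ for some $Y''\in H^{*}(\B V_{p})$.

Setting $u=\theta=0$ in $Y''$ gives a class in $H^{*}(V_{p})$ that represents $\pm T^{pc+\lambda_{m}+a_{q}+\mu}pt$. Finally,
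$$
\lambda_{m}+\lambda_{q}=2\epsilon(6m+6q+2j)\leq(12n+4)\epsilon p+O(\sqrt p).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} $(3)$]
Suppose $M$ is not geometrically uniruled and $\phi\neq id$. Take $\hbar$ from Lemma \ref{hbar}. We will show that
\begin{equation}\label{final}
\gamma(\phi^{k})\geq\hbar/(24n+9)\quad\text{for all }k\geq1,
\end{equation}
so that $\phi$ is not recurrent. Fix $k$ and $\epsilon>\gamma(\phi^{k})$. After a small perturbation of $H$, the map $\phi$ is strongly non-degenerate, $\gamma(\phi^{k})<\epsilon$ still holds, and $\gamma_{pt}(H)\geq\hbar$. Let $p=1+jk$ be a large prime. Proposition \ref{point}, applied to $H$ and to $H^{(-1)}$, gives
$$
\gamma_{pt}(H^{(p)})\geq p\,\gamma_{pt}(H)-(24n+8)\epsilon p-O(\sqrt p).
$$
On the other hand, multiplying $j$ times by the classes of Lemma \ref{tau} and using (\ref{classical}) gives
$$
c(pt,H)\leq c(pt,H^{(p)})+j\,v(\alpha(\tau')),\qquad c(pt,H^{(-1)})\leq c(pt,H^{(-p)})+j\,v(\alpha(\tau)).
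$$
Since $\alpha(\tau)\alpha(\tau')=T^{\epsilon}$, these add up to $\gamma_{pt}(H^{(p)})\leq\gamma_{pt}(H)+j\epsilon$. Therefore
$$
(p-1)\hbar\leq(24n+9)\epsilon p+O(\sqrt p).
$$
Letting $p\to\infty$ and $\epsilon\to\gamma(\phi^{k})$ proves (\ref{final}).

It remains to deduce conjecture (i). For generic $J$, the simple spheres in a class $A$ sweep out a set of dimension at most $2n+2c_{1}(A)-4$ \cite{MS}. If spheres cover $M$, then some class with $\omega(A)>0$ has $c_{1}(A)\geq2$.
\end{proof}

\section{Examples and extensions}\label{sec:ex}

Since $\gamma$ is bounded above by the Hofer norm, Theorem \ref{main} also holds with the Hofer norm in place of $\gamma$. We end with three examples.

\begin{example}
Suppose that some iterate $\phi^{l}$ is non-degenerate and has more than $\dim H^{*}(M;\mathbb{Q})$ fixed points. Then $\beta(\phi^{l})>0$, and
$$
\inf_{k\geq l}\gamma(\phi^{k})\geq\beta(\phi^{l})/(12n+26).
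$$
The right-hand side is Hofer continuous in $\phi$, so a whole Hofer neighborhood of $\phi$ consists of non-recurrent maps. In contrast to Theorem 3.1 of \cite{CGG1}, none of the periodic points needs to be hyperbolic.
\end{example}

\begin{example}
Every symplectic manifold of dimension at most six is semipositive, so conjecture (i) holds in these dimensions. In all dimensions it holds when $\omega$ or $c_{1}$ vanishes on $\pi_{2}(M)$, and for negative monotone manifolds with minimal Chern number at least $n-2$.
\end{example}

\begin{example}
Theorem \ref{main} $(3)$ is stronger than conjecture (i). Let $M$ be a smooth projective surface or threefold of non-negative Kodaira dimension, with any K\"ahler form. No rational curve passes through a very general point of $M$. So the identity is its only recurrent Hamiltonian diffeomorphism. If $M$ is a blow-up at a point, then a line in the exceptional divisor has positive area and positive Chern number, and the conjecture makes no prediction.
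\end{example}

\end{document}
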